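\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\exaff}{\mathrm{ex}_{\mathrm{aff}}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\re}{\operatorname{Re}}
\let\epsilon=\varepsilon

\title{A triple exponential bound for vector space Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R_q(t;k)$ be the least $n$ for which every $k$-coloring of the one-dimensional subspaces of $\F_q^n$ has a monochromatic $t$-dimensional subspace. All previous upper bounds were at best towers whose height grows with $t$, even for $q=k=2$. We prove that $R_q(t;k)\le\exp\exp\big((kq^t)^{Ct}\big)$ for every prime power $q$, where $C$ is an absolute constant. This improves results of Frederickson and Yepremyan and of Bishnoi and Kucheriya, and answers a question of the latter authors. The main tool is a local inverse theorem for the Gowers norms, which gives density increments on affine subspaces of polynomial dimension. It holds in every characteristic, is explicit in the order of the norm, and is proved without Freiman-type theorems.
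\end{abstract}

\section{Introduction}

We study the size of Ramsey numbers for points in finite vector spaces. Let $R_q(t_1,\dots,t_k)$ be the least $n$ such that, whenever the one-dimensional subspaces of $\F_q^n$ are colored with colors $1,\dots,k$, some $t_i$-dimensional subspace has all its one-dimensional subspaces in color $i$. When every $t_i$ equals $t$, this number is written $R_q(t;k)$. Graham, Leeb, and Rothschild \cite{GLR} proved that these numbers are finite. Their proof and that of Spencer \cite{Sp} give enormous bounds.

Better estimates have been available over the two smallest fields. Taylor's work on disjoint unions \cite{Ta} bounds $R_2(t;k)$ by a tower of height $2k(t-1)$. Frederickson and Yepremyan \cite{FY} lowered the height and included $\F_3$.

\begin{theorem}[Frederickson, Yepremyan]\label{thm:FY}
For $q\in\{2,3\}$ and $k,t\ge2$, the number $R_q(t;k)$ is at most a tower of height $(k-1)(t-1)+1$, with a constant base and with $3t$ at the top.
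\end{theorem}

Over $\F_2$, Bishnoi and Kucheriya \cite{BK} recently made the height independent of $k$, at the price of an exponential dependence on $t$. Put $\mathrm{twr}_1(x)=x$ and $\mathrm{twr}_{i+1}(x)=2^{\mathrm{twr}_i(x)}$.

\begin{theorem}[Bishnoi, Kucheriya]\label{thm:BK}
For each $t\ge2$ there is $c_t$ such that $R_2(t;k)\le\mathrm{twr}_{2^{t-1}-1}(c_tk\log k)$ for all $k\ge2$.
\end{theorem}

They asked whether $R_3(t;k)$ also admits a tower bound of height independent of $k$. We show that the height can be made independent of $k$, $t$, and $q$ at once.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every prime power $q$ and all $k,t\ge2$,
\[R_q(t;k)\le\exp\exp\big((kq^t)^{Ct}\big).\]
In particular, $R_q(t,t)\le\exp\exp\exp\big(O(t^2\log q)\big)$.
\end{theorem}

For fixed $q$ and $t$, this is doubly exponential in a power of $k$. As $k\to\infty$ it improves Theorem \ref{thm:BK} for every $t\ge4$, while Theorem \ref{thm:BK} remains stronger for $t\le3$. A gap remains, since the local lemma only gives $R_2(t,t)=\Omega(2^t/t)$ (see \cite{FY}).

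In the off-diagonal case, \cite{FY} bounds $R_q(s,t)$ for $q\in\{2,3\}$ by a tower of height $s$, and Hunter and Pohoata \cite{HP} proved that $R_2(2,t)=O(t^7)$. Our next bound is of interest when $s$ is large or $q>3$.

\begin{theorem}\label{thm:off}
There is an absolute constant $C$ such that for every prime power $q$ and all $t\ge s\ge2$,
\[R_q(s,t)\le\exp\exp\big((q^st)^{Cs}\big).\]
\end{theorem}

The proof of Theorem \ref{thm:FY} repeatedly finds a monochromatic affine subspace and passes to its direction space. Each such step replaces the dimension by roughly its logarithm. We instead pass to affine subspaces on which a color class is well distributed, and the following result lets us do so with only a polynomial loss. The Gowers norms $\|\cdot\|_{U^s}$ are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:model}
There is an absolute constant $C$ with the following property. Let $s,m\ge1$, $0<\epsilon\le1/2$, $0\le\beta\le1$, and $n\ge(qm/\epsilon)^{2^{Cs^3}}$. If $f:\F_q^n\to[0,1]$ has average at most $\beta$ on every affine subspace of dimension $m$, then $\|f-F\|_{U^s}\le\epsilon$ for some $F:\F_q^n\to[0,\beta]$.
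\end{theorem}

Theorem \ref{thm:model} plays the role that the local inverse theorem of Gowers \cite{Go01} plays in the integers. We need it with $s$ about $(q-1)t$, which is usually larger than the characteristic. The global inverse theorem of Tao and Ziegler \cite{TZ} covers this range but is qualitative. The quantitative theorems of Gowers and Mili\'cevi\'c \cite{GM} and of Mili\'cevi\'c \cite{Mi} for general $s$ assume characteristic at least $s$. We use none of these results.

Several ideas in the proof come from earlier work. The estimate for products of dual functions is that of Green and Tao \cite{GT}, and our use of duality follows \cite{Go10,RTTV}. Degree lowering, and the substitution of dual functions into an average, are due to Peluse and Prendiville \cite{PP}. Section \ref{sec:iso} is an approximate form of Brauer's diagonalization argument \cite{Br}. The increment of maximal translate densities in Section \ref{sec:ramsey} follows Chapman and Prendiville \cite{CP} and Sanders \cite{Sa}, who used it to bound Brauer and Rado numbers doubly exponentially in the number of colors. The main new step is in Section \ref{sec:lower}. There we construct a positive definite function of $d$ vectors that serves as a substitute for the leading form of a polynomial of degree $d$.

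\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ is the characteristic of $\F_q$ and $V$ is a finite vector space. Subspaces and dimensions are over $\F_q$ unless we say otherwise. The letter $C$ and the constants in $O(\cdot)$ are absolute, and $C$ may differ between statements. A complex function is \emph{bounded} if its modulus is at most $1$. We put $\langle f,g\rangle=\E f\bar g$, and $\widehat f(\chi)=\langle f,\chi\rangle$ for additive characters $\chi$. For a tuple $h$, we write $h^{j\to0}$ for the tuple with its $j$-th entry replaced by $0$. A function on an affine space is identified by translation with a function on a vector space.

Let $\cC$ denote complex conjugation. For a family $(f_\omega)$ indexed by $\omega\in\{0,1\}^s$, set
\[[(f_\omega)]=\E_{x\in V,\,a\in V^s}\prod_\omega\cC^{|\omega|}f_\omega(x+\omega\cdot a).\]
When all $f_\omega$ equal $f$, this is $\|f\|_{U^s}^{2^s}$. We use the following standard consequences of the Cauchy--Schwarz inequality (see \cite{Go01,TV}), in which all functions are bounded.

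\begin{enumerate}[label=(G\arabic*)]
\item We have $|[(f_\omega)]|^2\le[(f_{\omega^{i\to0}})]$ for each $i$, and $|[(f_\omega)]|\le\|f_0\|_{U^s}$. Also $|\E f|\le\|f\|_{U^s}$.
\item If $g_j:V^s\to\mathbb C$ does not depend on the $j$-th variable, then for every $x$,
\[\Big|\E_{h\in V^s}f(x+h_1+\dots+h_s)\prod_jg_j(h)\Big|\le\|f\|_{U^s}.\]
\item The average defining $\|f\|_{U^s}^{2^s}$ does not decrease if each $a_i$ is restricted to a subgroup $H_i$ of $V$.
\end{enumerate}

The \emph{dual function} of a family $(f_\omega)_{\omega\ne0}$ is
\[D(f_\omega)(x)=\E_{a\in V^s}\prod_{\omega\ne0}\cC^{|\omega|+1}f_\omega(x+\omega\cdot a),\]
so that $[(f_\omega)]=\langle f_0,D(f_\omega)\rangle$. Let $\cD_s(V)$ be the convex hull of the dual functions of bounded families. Call $D(u_\omega)$ a \emph{basic test function} of order $s$ if every $u_\omega$ lies in $\cD_s(V)$, and let $\cT_s(V)$ be the convex hull of these. Both sets are compact and consist of bounded functions. Both are closed under conjugation, translation, and multiplication by scalars of modulus at most $1$. For $s=1$ they consist of constants.

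\begin{lemma}\label{lem:algebra}
Let $F,G\in\cD_s(V)$. Then $FG\in\cD_s(V)$, and $F\circ L\in\cD_s(V')$ for every affine map $L:V'\to V$. Moreover, $\|F\|_{U^s}\ge\|F\|_2^2$.
\end{lemma}

\begin{proof}
For the first two claims we may assume $F=D(f_\omega)$ and $G=D(g_\omega)$. Changes of variables give
\[FG=\E_{b\in V^s}D\big(f_\omega(\cdot)\,g_\omega(\cdot+\omega\cdot b)\big),\qquad F\circ L=\E_{b\in V^s}D\big(f_\omega(L(\cdot)+\omega\cdot b)\big).\]
By (G1), $|\langle f,F\rangle|\le\|f\|_{U^s}$ for all bounded $f$ and all $F\in\cD_s(V)$. Taking $f=F$ gives the last claim.
\end{proof}

The smaller class $\cT_s$ is still large enough to detect the $U^s$ norm.

\begin{lemma}\label{lem:test}
For every bounded $f$ there is $T\in\cT_s(V)$ with $|\langle f,T\rangle|\ge\|f\|_{U^s}^{2^{2s^2}}$.
\end{lemma}

\begin{proof}
Put $\delta_0=\|f\|_{U^s}^{2^s}$ and $\delta_{j+1}=\delta_j^{2^{s-j}}$. For $j=0,\dots,s$ we construct a family with $|[(f_\omega)]|\ge\delta_j$, in which $f_\omega=f$ if $\omega_1=\dots=\omega_j=0$, and $f_\omega\in\cD_s(V)$ otherwise. The case $j=0$ is immediate. The case $j=s$ proves the lemma, as $s+s(s+1)/2\le2s^2$.

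Given the family for some $j<s$, let $\tau$ be the $(j+1)$-st unit vector. By the symmetry of the cube, $[(f_\omega)]$ is the conjugate of $\langle f_\tau,u\rangle$, where $u\in\cD_s(V)$ is determined by the other members of the family. Hence $\|u\|_2\ge\delta_j$, and replacing $f_\tau$ by $u$ changes the average to $\|u\|_2^2\ge\delta_j^2$. Now apply the first inequality of (G1) for $i=j+2,\dots,s$. This produces a family with average at least $\delta_{j+1}$, whose member at $\omega$ is the previous member at $(\omega_1,\dots,\omega_{j+1},0,\dots,0)$. It has the required form.
\end{proof}

Besides the minimax theorem, we quote two further results.

\begin{lemma}[Olson \cite{Ol}]\label{lem:olson}
Any sequence of $(p-1)r+1$ elements of $\F_p^r$ has a nonempty subsequence with sum zero.
\end{lemma}

\begin{lemma}[Finner \cite{Fi}]\label{lem:finner}
Let $E_1,\dots,E_s$ be events determined by finitely many independent random variables, each of which affects at most $r$ of the events. Then $\Pr[\bigcap_iE_i]\le\prod_i\Pr[E_i]^{1/r}$.
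\end{lemma}

\section{Isotropic Subspaces}\label{sec:iso}

A multilinear form vanishes on a subspace of polynomial dimension. In this section we prove an approximate version of this fact.

A \emph{length} on $V$ is an even, subadditive function $\ell:V\to[0,\infty)$ with $\ell(0)=0$. Let $K,s\ge2$. We call $\delta:V^d\to\mathbb R$ \emph{$(K,s)$-tame} if the following holds for each $j$ and each choice of the variables other than $h_j$:
\begin{itemize}
\item $\delta(h)-\delta(h^{j\to0})=\ell(h_j)^2$ for some length $\ell$, and
\item for every $0<\eta\le1$, we have $\ell^2\le\eta$ on an $\F_p$-subspace of $\F_p$-codimension at most $(K/\eta)^s$.
\end{itemize}
Tameness is preserved by adding a constant, fixing variables, inserting dummy variables, rescaling a variable, and restricting to an $\F_p$-subspace. A sum of $N$ functions that are $(K,s)$-tame is $(N^2K,s)$-tame. If $\delta$ is tame and $\delta(0)=0$, then $\delta\ge0$, and $\sqrt\delta$ is even and subadditive in each variable.

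\begin{lemma}\label{lem:vector}
Let $V$ be a vector space over $\F_p$, let $\delta:V^d\to\mathbb R$ be $(K,s)$-tame with $\delta(0)=0$, and let $0<\eta\le1$. If $\dim_{\F_p}V\ge(pK/\eta)^{(Csd)^d}$, then $\delta(w,\dots,w)\le\eta$ for some $w\ne0$.
\end{lemma}

\begin{proof}
We induct on $d$. The case $d=1$ follows from the definition, so let $d\ge2$. Put
\[L=pK/\eta,\qquad r=\lfloor(4K/\eta)^s\rfloor,\qquad M=(p-1)r+1,\qquad\eta'=\eta/(4d^3M^{2d}).\]
Set $u_0=0$. We choose linearly independent vectors $u_1,\dots,u_M$ in turn. To choose $u_i$, list the functions obtained from $\delta$ by fixing a nonempty proper subset of the variables at values in $\{u_0,\dots,u_{i-1}\}$. Subtract from each its value at the origin, and regard it as a function of $d-1$ variables. These functions are nonnegative, and there are at most $(M+1)^d$ of them. Apply the inductive hypothesis to their sum, with accuracy $\eta'$, on a complement of $\spn\{u_1,\dots,u_{i-1}\}$, and let $u_i$ be the resulting vector. The dimension suffices for large $C$, because $p(M+1)^{2d}K/\eta'\le L^{O(sd)}$.

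Consider a nonconstant tuple of indices in $\{0,\dots,M\}$. By construction, replacing all occurrences of its largest index by $0$ lowers the corresponding value of $\delta$ by at most $\eta'$. Repeating this, we obtain
\begin{equation}\label{eq:offdiag}
\delta(u_{i_1},\dots,u_{i_d})\le d\eta'\qquad\text{unless }i_1=\dots=i_d\ne0.
\end{equation}

Let $u=u_1+\dots+u_M$. By tameness, $\delta(w,u,\dots,u)\le\delta(0,u,\dots,u)+\eta/4$ for all $w$ in a subspace of codimension at most $r$. By Lemma \ref{lem:olson}, this subspace contains $w=\sum_{i\in I}u_i$ for some nonempty $I$. Write $\ell=\sqrt\delta$ and $\zeta=M^d\sqrt{d\eta'}=\sqrt\eta/(2d)$. Subadditivity and \eqref{eq:offdiag} give $\ell(0,u,\dots,u)\le\zeta$, so
\[\ell(w,u,\dots,u)\le\sqrt\eta/2+\zeta.\]
Now change the entries $u$ to $w$ one at a time. Each change alters $\ell$ by at most its value at a tuple with first entry $w$, one entry $u-w$, and all other entries in $\{u,w\}$. Since $w$ and $u-w$ involve disjoint sets of indices, that value is at most $\zeta$, by \eqref{eq:offdiag} and subadditivity. Thus $\ell(w,\dots,w)\le\sqrt\eta/2+d\zeta=\sqrt\eta$.
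\end{proof}

\begin{proposition}\label{prop:iso}
Let $\delta:V^d\to\mathbb R$ be $(K,s)$-tame with $\delta(0)=0$, and let $0<\eta\le1$. If $\dim V\ge(qKm/\eta)^{(Csd)^{d+1}}$, then $\delta\le\eta$ on $W^d$ for some subspace $W$ of dimension $m$.
\end{proposition}

\begin{proof}
Put $\eta'=\eta/(dm^{2d})$. We choose a basis $w_1,\dots,w_m$ of $W$ in turn. To choose $w_i$, list the functions obtained from $\delta$ as follows: each variable is either multiplied by a nonzero scalar, or fixed at $0$, or fixed at a multiple of one of $w_1,\dots,w_{i-1}$. There are at most $(qm)^d$ of them. Subtract from each its value at the origin, and apply Lemma \ref{lem:vector} to their sum, with accuracy $\eta'$, on an $\F_q$-complement of $\spn\{w_1,\dots,w_{i-1}\}$. This gives $w_i$.

Suppose each entry of $h$ is a multiple of a basis vector. Replacing all multiples of the last basis vector that occurs by $0$ lowers $\delta(h)$ by at most $\eta'$. Hence $\delta(h)\le d\eta'$. By subadditivity, $\sqrt\delta\le m^d\sqrt{d\eta'}=\sqrt\eta$ on $W^d$.
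\end{proof}

\section{Degree Lowering}\label{sec:lower}

A function $\psi$ on $V$ is \emph{positive definite} if $\widehat\psi\ge0$. A function $\Phi$ on $V^d$ is \emph{multi-positive} if it is positive definite in each variable, for every choice of the other variables. Setting the variables to zero one at a time shows that $|\Phi|\le\Phi(0)$ in this case.

For positive definite $\psi$, we write $g\prec\psi$ if $|\widehat g(\chi)|^2\le\widehat\psi(\chi)\rho(\chi)$ for all $\chi$, where $\rho\ge0$ and $\sum_\chi\rho(\chi)\le1$. By Cauchy--Schwarz, this implies
\begin{equation}\label{eq:lip}
|g(v)-g(0)|^2\le\sum_\chi\widehat\psi(\chi)|\chi(v)-1|^2=2\big(\psi(0)-\re\psi(v)\big).
\end{equation}
For functions on $V^d$, we write $\Theta\prec_j\Psi$ if this relation holds in the $j$-th variable for every choice of the others.

We need two operations on functions on $V^d$. With $\omega\circ h=(\omega_1h_1,\dots,\omega_dh_d)$, define
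\begin{align*}
B\Theta(h)&=\E_{y\in V^d}\prod_{\omega\in\{0,1\}^d}\cC^{d-|\omega|}\Theta(y+\omega\circ h),\\
D\Theta(h)&=\E_{b_1,\dots,b_{d+1}\in V^d}\prod_{0\ne\omega\in\{0,1\}^{d+1}}\cC^{|\omega|+1}\Theta(h+\omega\cdot b).
\end{align*}
The second is the dual function of order $d+1$ on the space $V^d$. Both preserve boundedness.

\begin{lemma}\label{lem:positive}
Let $\Theta$ and $\Psi$ be bounded functions on $V^d$, and let $\Phi=DB\Psi$.
\begin{enumerate}[label=(\alph*)]
\item $\Phi$ is multi-positive.
\item If $\Theta\prec_j\Psi$, then $DB\Theta\prec_j\Phi$.
\item $\Phi(0)-\re\Phi$ is $(2,d+1)$-tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=d+1$. Fix $j$ and the variables other than $h_j$, which we denote by $h'$. As a function of $h_j$, $B\Psi$ is an average of autocorrelations $v\mapsto\E_yg(y+v)\overline{g(y)}$. Here each $g$ is a product of restrictions of $\Psi$ and $\overline\Psi$ to the $j$-th variable. An autocorrelation has Fourier transform $|\widehat g|^2$, so $B\Psi$ is multi-positive.

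Let $b'=(b_1',\dots,b_s')$ consist of the coordinates of the $b_i$ other than the $j$-th. Let $\psi_{\omega,b'}$ be the restriction of $\cC^{|\omega|+1}B\Psi$ to the $j$-th variable, with the others fixed at $h'+\omega\cdot b'$. This function is bounded and positive definite. The Fourier transform of $\Phi$ in the $j$-th variable is
\begin{equation}\label{eq:nu}
\nu(\chi)=\E_{b'}\sum\ \prod_{\omega\ne0}\widehat\psi_{\omega,b'}(\chi_\omega),
\end{equation}
where the sum is over families of characters with $\prod_{\omega\ne0}\chi_\omega=\chi$ and $\prod_{\omega:\,\omega_i=1}\chi_\omega=1$ for every $i$. This proves (a).

For (b), note that $\prec$ is preserved when the same operation from the following list is applied to both sides: conjugation, products, averages, and autocorrelation. The new weight $\rho$ is respectively the reflection, convolution, average, or square of the old weights. For products and averages this uses Cauchy--Schwarz. Therefore $B\Theta\prec_jB\Psi$. Now apply Cauchy--Schwarz to the analogue of \eqref{eq:nu} for $DB\Theta$. The squared modulus of its coefficient at $\chi$ is at most $\nu(\chi)\rho(\chi)$, where $\rho(\chi)$ is the right side of \eqref{eq:nu} with each $\widehat\psi_{\omega,b'}$ replaced by the corresponding weight. Since $\sum_\chi\rho(\chi)\le1$, part (b) follows.

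For (c), choose $b'$ uniformly. Then, using an independent random seed for each $\omega\ne0$, choose $\chi_\omega$ with probabilities $\widehat\psi_{\omega,b'}$. These sum to at most $1$, and with the remaining probability we leave $\chi_\omega$ undefined. Let
\[X_i=\prod_{\omega\ne0,\ \omega_i=0}\chi_\omega,\]
which is undefined if one of its factors is. The constraints in \eqref{eq:nu} force $X_1=\dots=X_s=\chi$. The variable $b_i'$ does not affect $X_i$, and the seed of $\omega$ does not affect $X_i$ when $\omega_i=1$. So Lemma \ref{lem:finner} gives $\nu(\chi)\le\prod_i\Pr[X_i=\chi]^{1/(s-1)}$. By the AM--GM inequality,
\[\sum_\chi\nu(\chi)^{1-1/s}\le\sum_\chi\frac1s\sum_i\Pr[X_i=\chi]\le1.\]
It follows that the characters with $\nu(\chi)<(\eta/2)^s$ have total mass at most $\eta/2$. There are at most $(2/\eta)^s$ other characters. Finally,
\[\Phi(h^{j\to0})-\re\Phi(h)=\frac12\sum_\chi\nu(\chi)|\chi(h_j)-1|^2.\]
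This is the square of a length, and it is at most $\eta$ on the common kernel of those other characters.
\end{proof}

We now show that correlation with a test function of order $d+1$ can be detected by the $U^d$ norm on the cosets of a large subspace. It is essential that the subspace does not depend on $f$.

\begin{proposition}\label{prop:lower}
Let $d\ge1$ and $0<\eta\le1/2$, and let $T_1,\dots,T_M$ be basic test functions of order $d+1$ on $V$. If $\dim V\ge(qMm/\eta)^{2^{Cd^2}}$, then there is a subspace $W$ of dimension $m$ such that every bounded $f$ with $\max_i|\langle f,T_i\rangle|\ge\eta$ satisfies
\[\E_{x\in V}\|f\|_{U^d(x+W)}\ge\kappa/2,\qquad\text{where }\kappa=\eta^{2^{2d+3}}.\]
\end{proposition}

\begin{proof}
Consider one of the test functions $T=D(u_\omega)$. For $\omega\in\{0,1\}^d$, abbreviate $u_{(\omega,0)}$ to $u_\omega$. For bounded $f$, define $\Theta:V^d\to\mathbb C$ by
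\[\Theta(a)=\E_xf(x)\prod_{0\ne\omega\in\{0,1\}^d}\cC^{|\omega|}u_\omega(x+\omega\cdot a).\]

\emph{Choosing $W$.} Fix $j$ and the variables other than $a_j$. Grouping the factors according to $\omega_j$ gives $\Theta(a)=\E_xg(x)v(x+a_j)$, where $g$ and $v$ are bounded and $v$ does not involve $f$. Put $\Psi_j(a)=\E_xv(x+a_j)\overline{v(x)}$. This defines a bounded function on $V^d$ that is independent of $f$. Parseval's identity for $g$ shows that $\Theta\prec_j\Psi_j$. Let $\Phi_j=DB\Psi_j$.

Sum the functions $\Phi_j(0)-\re\Phi_j$ over all $j$ and all $M$ test functions. By Lemma \ref{lem:positive}(c), the sum is $(2M^2d^2,d+1)$-tame. Proposition \ref{prop:iso} then provides a subspace $W$ of dimension $m$ such that, for every test function and every $j$,
\begin{equation}\label{eq:W}
\Phi_j(0)-\re\Phi_j(h)\le\kappa^2/(8d^2)\qquad\text{for all }h\in W^d.
\end{equation}

Now suppose that $|\langle f,T\rangle|\ge\eta$, and let $\sigma=DB\Theta$.

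\emph{The value $\sigma(0)$ is large.} Separating the faces $\omega_{d+1}=0$ and $\omega_{d+1}=1$ expresses $\langle f,T\rangle$ as the inner product of $\Theta$ with a bounded function. Hence $\|\Theta\|_2\ge\eta$. Each $u_\omega$ lies in $\cD_{d+1}(V)$, so Lemma \ref{lem:algebra} shows that $\Theta$, and then $B\Theta$, lie in $\cD_{d+1}(V^d)$. The quantity $\|B\Theta\|_2^2$ is the average defining $\|\Theta\|_{U^{d+1}(V^d)}^{2^{d+1}}$, with the first $d$ directions restricted to the coordinate subgroups of $V^d$. By Lemma \ref{lem:algebra} and (G3),
\[\|B\Theta\|_{U^{d+1}}\ge\|B\Theta\|_2^2\ge\|\Theta\|_{U^{d+1}}^{2^{d+1}}\ge\eta^{2^{d+2}}.\]
Since $\sigma$ is multi-positive,
\[\sigma(0)=\max|\sigma|\ge\langle B\Theta,\sigma\rangle=\|B\Theta\|_{U^{d+1}}^{2^{d+1}}\ge\kappa.\]

\emph{The function $\sigma$ is nearly constant on $W^d$.} By Lemma \ref{lem:positive}(b), $\sigma\prec_j\Phi_j$ for each $j$. For $h\in W^d$, inequalities \eqref{eq:lip} and \eqref{eq:W} give
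\[|\sigma(h)-\sigma(h^{j\to0})|^2\le2\big(\Phi_j(h^{j\to0})-\re\Phi_j(h)\big)\le\kappa^2/(4d^2).\]
Setting the variables to zero in turn, we get $|\sigma(h)-\sigma(0)|\le\kappa/2$. Thus $|\E_{h\in W^d}\sigma(h)|\ge\kappa/2$.

\emph{Returning to $f$.} For a function $G$ on $V^d$, let
\[N(G)=\E_{z\in V^d}\sup\Big|\E_{h\in W^d}G(z+h)\prod_jg_j(h)\Big|,\]
where the supremum is over bounded $g_1,\dots,g_d$ with $g_j$ independent of $h_j$. We claim that
\[|\E_{h\in W^d}\sigma(h)|\le N(B\Theta)\le N(\Theta)\le\E_x\|f\|_{U^d(x+W)},\]
which will finish the proof.

For the first inequality, in the definition of $\sigma(h)$ subtract $h_j$ from the $j$-th coordinate of $b_j$, for each $j\le d$. The factor indexed by $\omega$ is then independent of $h_j$ whenever $\omega_j=1$. The only factor not of this kind is $B\Theta(b_{d+1}+h)$, and $b_{d+1}$ is uniform.

For the second, every factor in the definition of $B\Theta(z+h)$ other than $\Theta(y+z+h)$ is independent of some $h_j$.

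For the third, replace $x$ by $x-\sum_j(z_j+h_j)$ in the definition of $\Theta(z+h)$. Each factor $u_\omega$ becomes independent of some $h_j$, while $f$ is evaluated at $x-\sum_jz_j-\sum_jh_j$. Now apply (G2) on each coset of $W$.
\end{proof}

\section{Proof of Theorem \ref{thm:model}}

Iterating Proposition \ref{prop:lower} shows that test functions are nearly constant on large affine subspaces.

\begin{proposition}\label{prop:constant}
There are exponents $\Gamma_s\le2^{Cs^3}$ with the following property. Let $T\in\cT_s(V)$, $m\ge1$, and $0<\eta\le1/2$. If $\dim V\ge(qm/\eta)^{\Gamma_s}$, then $V$ has a partition into affine subspaces of dimension $m$ such that $\|T-T'\|_1\le\eta$ for some $T'$ that is constant on each part.
\end{proposition}

\begin{proof}
We induct on $s$, starting with $\Gamma_1=1$. Let $s=d+1\ge2$, and put
\[M=\lceil64/\eta^2\rceil,\qquad\kappa=(\eta/8)^{2^{2d+3}},\qquad\tau=(\kappa/2)^{2^{2d^2}},\qquad m'=\big\lceil(2qm/(\eta\tau))^{\Gamma_d}\big\rceil.\]
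By sampling from the convex combination that represents $T$, we find basic test functions $T_1,\dots,T_M$ whose average is within $\eta/8$ of $T$ in $L^2$. Apply Proposition \ref{prop:lower} to them, with parameter $\eta/8$, to obtain a subspace $W$ of dimension $m'$. This is possible for some $\Gamma_{d+1}\le2^{O(d^2)}\Gamma_d$, which gives the stated bound on $\Gamma_s$.

Let $\mathcal S$ be the set of functions on $V$ whose restriction to every coset of $W$ belongs to $\cT_d$. Suppose $f$ is bounded and $|\langle f,T\rangle|\ge\eta/4$. Then $|\langle f,T_i\rangle|\ge\eta/8$ for some $i$, so $\E_x\|f\|_{U^d(x+W)}\ge\kappa/2$. Lemma \ref{lem:test} on each coset, together with Jensen's inequality, gives $S\in\mathcal S$ with $\re\langle f,S\rangle\ge\tau$. Since $\mathcal S$ is compact, convex, and contains $0$, the minimax theorem yields
\[\min_{S\in\mathcal S}\|T-S/\tau\|_1=\max_{|f|\le1}\Big(\re\langle f,T\rangle-\frac1\tau\max_{S\in\mathcal S}\re\langle f,S\rangle\Big)\le\eta/4.\]
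Take a minimizer $S$, and apply the inductive hypothesis to it on each coset of $W$ with accuracy $\eta\tau/2$. Dividing the resulting approximation by $\tau$ gives $T'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $\eta=\frac12\epsilon^{2^{2s^2}}$, and write $g_+=\max(\re g,0)$. Given $T\in\cT_s$, take $T'$ from Proposition \ref{prop:constant}. Since $T'_+$ is nonnegative and constant on each part of the partition,
\[\E f\re T\le\E fT'_++\eta\le\beta\,\E T'_++\eta\le\beta\,\E T_++2\eta.\]
The minimax theorem now gives
\[\min_{0\le F\le\beta}\ \max_{T\in\cT_s}\re\langle f-F,T\rangle=\max_{T\in\cT_s}\big(\E f\re T-\beta\,\E T_+\big)\le2\eta.\]
For a minimizer $F$, the function $f-F$ is bounded, and Lemma \ref{lem:test} shows that $\|f-F\|_{U^s}\le\epsilon$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:off}}\label{sec:ramsey}

We first show that a set with no density increment contains affine subspaces in almost every direction.

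\begin{lemma}\label{lem:extend}
Let $j,m\ge1$ and $0<\mu,\theta\le1$. Put $c=q^{-j}/8$ and $\gamma=\frac14(\mu/2)^{q^j}$, and let $W$ be a subspace with
\[\dim W\ge\big(qm/(\theta\gamma)\big)^{2^{C(qj)^3}}.\]
Suppose $A\subseteq z+W$ has density at least $\mu$, and has density at most $(1+c)\mu$ in every $m$-dimensional affine subspace of $z+W$. Then for all but a $\theta$-fraction of the tuples $h\in W^j$, at least a $\gamma$-fraction of the points $x\in z+W$ satisfy $x+\spn\{h_1,\dots,h_j\}\subseteq A$.
\end{lemma}

\begin{proof}
Let $s=j(q-1)+1$ and $\epsilon=\theta\gamma q^{-j}\le c\mu$. Theorem \ref{thm:model} gives $F$ on $z+W$ with $0\le F\le\min\{1,(1+c)\mu\}$ and $\|1_A-F\|_{U^s}\le\epsilon$. In particular $\E F\ge(1-c)\mu$. By Markov's inequality applied to $(1+c)\mu-F$, we have $F\ge\mu/2$ outside a set of density at most $4c=q^{-j}/2$. Write
\[\Lambda_g(h)=\E_{x\in z+W}\prod_{\lambda\in\F_q^j}g(x+\lambda\cdot h).\]
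A union bound over $\lambda$ shows that $\Lambda_F(h)\ge2\gamma$ for every $h$. By Markov's inequality again, it suffices to prove that $\E_h|\Lambda_{1_A}(h)-\Lambda_F(h)|\le q^j\epsilon$.

By telescoping, this expectation is a sum of $q^j$ terms of the form $\E_{x,h}\psi(h)\prod_\lambda g_\lambda(x+\lambda\cdot h)$. In each term all functions are bounded, and $g_{\lambda^*}=1_A-F$ for one index $\lambda^*$. Introduce $s$ independent uniform elements of $W$, namely $y_0$ and $y_{i,\xi}$ for $1\le i\le j$ and $\xi\in\F_q\setminus\{\lambda_i^*\}$. Substitute
\[h_i\mapsto h_i+\sum_\xi y_{i,\xi},\qquad x\mapsto x+y_0-\sum_{i,\xi}\xi y_{i,\xi}.\]
Then $x+\lambda\cdot h$ increases by $y_0+\sum_{i,\xi}(\lambda_i-\xi)y_{i,\xi}$. The factor $\psi$ is independent of $y_0$. For $\lambda\ne\lambda^*$, the factor $g_\lambda$ is independent of $y_{i,\lambda_i}$ for any $i$ with $\lambda_i\ne\lambda_i^*$. All $s$ variables appear in $g_{\lambda^*}$ with nonzero coefficients. After rescaling them, (G2) bounds the term by $\epsilon$.
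\end{proof}

As in \cite{FY}, call a set of nonzero vectors \emph{projectively determined} if it is closed under multiplication by nonzero scalars. Both Ramsey bounds follow from the next statement.

\begin{proposition}\label{prop:ramsey}
Let $t\ge2$, $k,m_*\ge1$, and $0<\alpha\le1/2$. Let $A_1,\dots,A_k\subseteq\F_q^n\setminus\{0\}$ be projectively determined. Suppose that in every subspace of dimension at least $m_*$, some $A_i$ has density at least $\alpha$. If
\[n\ge(m_*/\alpha)^E,\qquad\text{where }\log E=\big(Ckq^t\log(2/\alpha)\big)^t,\]
then some $A_i\cup\{0\}$ contains a subspace of dimension $t$.
\end{proposition}

\begin{proof}
Call a tuple of vectors \emph{$i$-good} if all its nontrivial linear combinations lie in $A_i$. Such a tuple is linearly independent, so we need only find a good $t$-tuple. Define
\[\gamma_j=\tfrac14(\alpha/4)^{q^j},\qquad\theta_1=\alpha,\qquad\theta_{j+1}=\tfrac12q^{-j-1}\theta_j\gamma_j,\qquad m_0=\max\{m_*,\lceil1/\theta_t\rceil\}.\]
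Then $m_0\le(m_*/\alpha)^{O(q^t)}$. Choose an integer $\Gamma=2^{O((qt)^3)}$ such that $\dim W\ge m^\Gamma$ suffices in Lemma \ref{lem:extend} whenever $m\ge m_0$, $j<t$, $\mu\ge\alpha/2$, and $\theta=\theta_j/2$. Choose an integer $K=O(kq^{t-1}\log(2/\alpha))$ with $(1+q^{1-t}/8)^K>(2/\alpha)^k$. Put $E_1=1$ and $E_{j+1}=(\Gamma E_j)^K$. We prove the following by induction on $j\le t$.

\medskip
\noindent\emph{Claim.} If $m\ge m_0$ and $X$ is a subspace of dimension at least $m^{E_j}$, then there are an index $i$ and subspaces $W_0\subseteq W\subseteq X$ such that $\dim W_0\ge m$, the set $A_i$ has density at least $\alpha$ in $W_0$, and at least a $\theta_j$-fraction of $W^j$ is $i$-good.
\medskip

For $j=1$, take $W_0=W=X$. Assume the claim for some $j<t$, and let $\dim X\ge m^{E_{j+1}}$. Put $c=q^{-j}/8$ and $n_r=m^{(\Gamma E_j)^r}$ for $0\le r\le K$. For a subspace $U\subseteq X$, let
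\[\mu_i(U)=\max\Big\{\frac\alpha2,\ \max_{z\in X}\frac{|A_i\cap(z+U)|}{|U|}\Big\}.\]
By averaging, $\mu_i$ does not decrease on passing to a subspace.

Start with any $U\subseteq X$ of dimension $n_K$. If the current $U$ has dimension $n_{r+1}$ and contains a subspace $U'$ of dimension $n_r$ with $\mu_i(U')>(1+c)\mu_i(U)$ for some $i$, replace $U$ by $U'$. The product $\prod_i\mu_i(U)$ stays in $[(\alpha/2)^k,1]$, so fewer than $K$ replacements occur. We therefore end with $\dim U=n_{r+1}$ for some $r\ge0$, and with the following property.
\begin{itemize}
\item[$(*)$] Each $A_i$ has density at most $(1+c)\mu_i(U)$ in every translate within $X$ of every $n_r$-dimensional subspace of $U$.
\end{itemize}

Apply the claim for $j$ inside $U$, with $n_r^\Gamma$ in place of $m$, to obtain $i$ and $W_0\subseteq W\subseteq U$. Let $\mu=\mu_i(U)$. Since $A_i$ has density at least $\alpha$ in $W_0$, property $(*)$ and averaging give $\mu\ge\alpha/(1+c)>\alpha/2$. Hence $\mu$ is the density of $A_i$ in some translate of $U$. It follows that $A_i$ has density at least $\mu$ in $z+W$ for some $z\in X$.

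By $(*)$, Lemma \ref{lem:extend} applies to $A_i\cap(z+W)$, with $n_r$ in place of $m$ and with $\theta=\theta_j/2$. So at least a $\theta_j/2$-fraction of the tuples $h\in W^j$ are $i$-good and also satisfy $x+\spn\{h_1,\dots,h_j\}\subseteq A_i$ for at least a $\gamma_j$-fraction of $x\in z+W$. Since $A_i$ is projectively determined, each such tuple $(x,h)$ is $i$-good. The subspace $W^+=W+\F_qz$ has size at most $q|W|$, so these tuples form at least a $\theta_{j+1}$-fraction of $(W^+)^{j+1}$. Thus $i$, $W_0$, and $W^+$ satisfy the claim for $j+1$.

Finally, $\log E_t=(K+\dots+K^{t-1})\log\Gamma\le2K^{t-1}\log\Gamma$. As $(t-1)^2+3\le t^2$, our hypothesis gives $n\ge m_0^{E_t}$ when $C$ is large. The claim for $j=t$ then provides a good $t$-tuple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A_i$ be the set of nonzero vectors that span a line of color $i$. In every nonzero subspace, some $A_i$ has density at least $1/(2k)$. Proposition \ref{prop:ramsey} with $m_*=1$ and $\alpha=1/(2k)$ gives
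\[\log\log R_q(t;k)\le\big(O(kq^t\log k)\big)^t\le(kq^t)^{O(t)}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:off}]
Suppose there is no blue subspace of dimension $t$. In a subspace of dimension $m\ge t$, the red vectors then meet every $t$-dimensional subspace. The theorem of Bose and Burton \cite{BB} says that such a projectively determined set has at least $q^{m-t+1}-1$ elements, so its density is at least $q^{-t}$. Apply Proposition \ref{prop:ramsey} to the red set alone, with $k=1$, $m_*=t$, $\alpha=q^{-t}$, and target dimension $s$. This gives $\log\log R_q(s,t)\le(q^st)^{O(s)}$.
\end{proof}

Lemma \ref{lem:extend} also gives an explicit bound, over every finite field, on the largest size $\exaff(n,\F_q^t)$ of a subset of $\F_q^n$ containing no affine subspace of dimension $t$. For $q\in\{2,3\}$, much stronger bounds are known (see \cite{FY}).

\begin{corollary}
For $t\ge1$ and $n\ge3$, we have $\exaff(n,\F_q^t)\le2q^n(\log n)^{-1/(Cq^{t+3}t^3)}$.
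\end{corollary}

\begin{proof}
Let $A$ be an extremal set, and let $\alpha$ be the minimum of its density and $1/2$. Put $m_0=\lceil(2/\alpha)^{3q^t}\rceil$. Suppose $A$ has density $\mu\ge\alpha$ in an affine subspace of dimension at least $m^\Gamma$, where $m\ge m_0$ and $\Gamma=2^{O((qt)^3)}$ is a sufficiently large integer. At least half of the $t$-tuples of directions in that subspace are independent, so the conclusion of Lemma \ref{lem:extend} fails for $j=t$ and $\theta=1/4$. Hence $A$ has density greater than $(1+q^{-t}/8)\mu$ in an affine subspace of dimension $m$. This can be repeated only $O(q^t\log(1/\alpha))$ times, so $\log\log n=O(q^{t+3}t^3\log(1/\alpha))$.
\end{proof}

\section{Concluding Remarks}

We have not determined the order of growth of $R_q(t,t)$. The natural goal is a bound of the form $2^{O_q(t)}$, which for $q=2$ would match the random construction up to the constant in the exponent. Theorem \ref{thm:main} misses this by two exponentials.

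The loss occurs in Section \ref{sec:ramsey}. Each use of Theorem \ref{thm:model} replaces the dimension by a power of itself, and the nested iteration compounds this loss $(kq^t)^{O(t)}$ times. The size of the individual increments cannot be improved in Lemma \ref{lem:extend}. Indeed, the complement of a subspace of codimension $j$ has no density increment beyond a factor $1+O(q^{-j})$, yet a positive proportion of $j$-tuples of directions admit no affine subspace inside it. It would be interesting to find an iteration in which the polynomial losses do not compound, as a first step toward a doubly exponential bound.

\end{document}
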